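# An integral BGG resolution for quantum Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arkhipov identified the specialization of his quasi-BGG complex at $v=1$ in characteristic $p$ with the dual of Kempf's Cousin complex. This gives exactness at roots of unity of prime order, in finite type. We prove that the complex is exact over $\mathbb Z[v,v^{-1}]$ and after every base change, for every symmetrizable Kac–Moody algebra. We also lift the comparison with the Cousin complex to $\mathbb Z$. As applications, we present Lusztig's integral form of $U^-$ by generators and relations, and construct the quantum Frobenius map on it for all Cartan data and all roots of unity.

## 1. Introduction

### 1.1. The complex

Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix with symmetrizers $d_i$. Let $P$ be a weight lattice with linearly independent simple roots $\alpha_i$ and linearly independent simple coroots $h_i$. Let $W$ be the Weyl group. Fix $\rho\in P$ with $\langle h_i,\rho\rangle=1$ for all $i$, and put $w\cdot\mu=w(\mu+\rho)-\rho$.

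Put $\mathcal A=\mathbb Z[v^{\pm1}]$, $\mathbb K=\mathbb Q(v)$ and $v_i=v^{d_i}$. Let $U$ be the quantum group over $\mathbb K$, with the conventions of [Lu]. Let $U_{\mathcal A}$ be its divided power form, and put $\mathbf f=U^-_{\mathcal A}$. Write $M(\mu)=\mathbf f m_\mu$ for the Verma module over $\mathcal A$. For dominant $\lambda$, write $V(\lambda)$ for the Weyl module, the image of $M(\lambda)$ in the simple $U$-module of highest weight $\lambda$.

For dominant $\lambda$ and a reduced expression $w=s_{i_1}\cdots s_{i_k}$, put
$$m_w=F_{i_1}^{(a_1)}\cdots F_{i_k}^{(a_k)}m_\lambda,\qquad a_r=\langle h_{i_r},s_{i_{r+1}}\cdots s_{i_k}(\lambda+\rho)\rangle .$$
This is a singular vector of weight $w\cdot\lambda$, and it depends only on $w$ [Lu, 39.3.7]. Define
$$M_w(\lambda)=M(\lambda)\cap Um_w .$$
We have $M_{w'}(\lambda)\subset M_w(\lambda)$ when $w\le w'$ in the Bruhat order (see §5).

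Choose BGG signs $\epsilon(w',w)=\pm1$ on the Bruhat covers $w\lessdot w'$, with product $-1$ around each interval of length two. These exist by [BGG] and [Ku, Ch. IX]. The inclusions multiplied by these signs define a differential $\partial$ on
$$C_n(\lambda)=\bigoplus_{\ell(w)=n}M_w(\lambda).$$

In finite type, $C(\lambda)$ is Arkhipov's quasi-BGG complex $B^\bullet_{\mathcal A}(\lambda)$. Indeed, by [A2, §5.3] his quasi-Verma module is a flat family of submodules of $M(\lambda)$ over $\operatorname{Spec}\mathcal A$ with generic fibre $Um_w$, so it equals $M_w(\lambda)$. His differentials are the signed inclusions. Our proofs do not use this identification.

### 1.2. Previous results

- In the classical case in characteristic zero, exactness is the BGG theorem [BGG]. Its Kac–Moody versions are due to Garland–Lepowsky, Rocha-Caridi–Wallach and Kumar; see [Ku, Ch. IX].
- Heckenberger and Kolb [HK] prove exactness of the quantum BGG complex at complex parameters that are not roots of unity.
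- In finite type, Kempf [Ke] constructed the Cousin resolution $\mathcal K^\bullet_{\mathbb Z}(\lambda)$ of the dual Weyl module, by local cohomology along Schubert cells.
- The main theorem of [A2] identifies the dual of $C(\lambda)\otimes\overline{\mathbb F}_p$, where $v\mapsto1$, with $\mathcal K^\bullet_{\overline{\mathbb F}_p}(\lambda)$. Reduction modulo $p$ then gives exactness at roots of unity of order $p$ [A1].

The same reduction works for prime power orders. It cannot reach any other root of unity $\zeta\ne1$, because $\zeta-1$ is then a unit of $\mathbb Z[\zeta]$. Arkhipov conjectured exactness at all but finitely many roots of unity [A1, Introduction]. Kremnizer and Ssevviiri [KS] restated the problem of covering all roots of unity in 2025, and constructed a Cousin complex for quantum projective space.

### 1.3. New results

**Theorem A.** *For every symmetrizable Cartan matrix and every dominant $\lambda$, the sequence*
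$$\cdots\to C_2(\lambda)\to C_1(\lambda)\to C_0(\lambda)\to V(\lambda)\to0$$
*is exact. Each weight component is a bounded complex of finitely generated projective $\mathcal A$-modules. Hence the sequence stays exact after tensoring with any commutative $\mathcal A$-algebra.*

This proves Arkhipov's conjecture with no exceptional roots of unity, in every characteristic, and beyond finite type.

**Theorem B.** *In finite, simply connected type, the contragredient dual of $C(\lambda)\otimes_{\mathcal A}\mathbb Z$, where $v\mapsto 1$, is isomorphic to $\mathcal K^\bullet_{\mathbb Z}(\lambda)$ as a complex of modules over the Kostant form.*

Tensoring with $\overline{\mathbb F}_p$ recovers the main theorem of [A2].

Exactness over $\mathcal A$ itself gives an integral version of the quantum Gabber–Kac theorem [Lu, 33.1.3].

**Theorem C.** *The $\mathcal A$-algebra $\mathbf f$ is presented by the generators $F_i^{(n)}$ ($i\in I$, $n\geq 1$, with $F_i^{(0)}=1$) and the relations*
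$$F_i^{(a)}F_i^{(b)}={a+b\brack a}_{v_i}F_i^{(a+b)},\tag{1}$$
$$\sum_{r=0}^m(-1)^rv_i^{\,r(1-a_{ij}n-m)}F_i^{(r)}F_j^{(n)}F_i^{(m-r)}=0\qquad(i\ne j,\ n\ge1,\ m>-a_{ij}n).\tag{2}$$

The relations (2) are Lusztig's higher order Serre relations, which hold by [Lu, 7.1.5]. The new assertion is that these relations suffice.

Now let $\zeta\in\mathbb C$ be any root of unity. Put $\zeta_i=\zeta^{d_i}$, and let $l_i$ be the order of $\zeta_i^2$. Let $\mathbf f^*$ be the algebra attached to Lusztig's Cartan datum $a^*_{ij}=a_{ij}l_j/l_i$, $d_i^*=d_il_i^2$.

**Corollary D.** *With $v\mapsto\zeta$, there is an algebra homomorphism $\mathbf f\otimes\mathbb Z[\zeta]\to\mathbf f^*\otimes\mathbb Z[\zeta]$ sending $F_i^{(n)}$ to $F_i^{(n/l_i)}$ if $l_i\mid n$, and to $0$ otherwise.*

Lusztig [Lu, 35.1.7] proves this for Cartan data without odd cycles, under lower bounds on the $l_i$. McGerty [Mc] treats arbitrary Cartan data in the nondivisible case, and Lentner [Le] treats small orders in finite type. Corollary D needs none of these restrictions.

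### 1.4. Method and credit

We show that a natural map $C(\lambda)\to C(0)\otimes V(\lambda)$ is a quasi-isomorphism, by filtering $V(\lambda)$ by Demazure modules. Letting $\lambda$ grow then forces the higher homology of $C(0)$ to vanish.

The main tool is an integral version of the twisting functors of Arkhipov [A2], which were quantized by Andersen [An] and Pedersen [Pe]. Their natural map to the identity is familiar in classical category $\mathcal O$; compare [AS]. Exhaustion by Demazure modules follows the approach of Kumar and Mathieu to Kac–Moody groups [Ku]. The use of Kashiwara's string property comes from Ryom-Hansen's proof of quantum Kempf vanishing in finite type [RH]. Lemma 6 is an explicit integral form of his rank one calculation.

## 2. Conventions and quoted results

Unadorned tensor products are over $\mathcal A$, and $M_{\mathbb K}=\mathbb K\otimes M$. A *lattice* is a graded $U_{\mathcal A}$-stable $\mathcal A$-submodule of a weight $U$-module. A submodule is *saturated* if the quotient is $\mathcal A$-torsion-free.

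When $i$ is fixed, we write $E,F,q$ for $E_i,F_i,v_i$, and take quantum numbers in base $q$. The *$i$-weight* of a vector of weight $\nu$ is $\langle h_i,\nu\rangle$.

We use the triangular decomposition and the fact that $\mathbf f=U^-\cap U_{\mathcal A}$ is an $\mathcal A$-free domain. We also use the following results.

**(F1) Braid operators** [Lu, 5.2.2, 37.1.2–3]. The automorphism $T_i=T''_{i,1}$ preserves $U_{\mathcal A}$ and acts on weights by $s_i$. Every integrable $U$-module has an operator $\sigma=T'_{i,-1}$ with $\sigma(um)=T_i^{-1}(u)\sigma(m)$. If $\eta$ has $i$-weight $L$ and $E\eta=0$, then the vectors $\eta_k=F^{(k)}\eta$, $0\le k\le L$, satisfy
$$\sigma(\eta_k)=(-1)^kq^{-k(L-k+1)}\eta_{L-k}.$$

**(F2) Rank one factorization** [Lu, 38.1], [Ki, §2]. Put $\mathbf p_i=\mathbf f\cap T_iU^-$ and $\mathbf p_i'=\mathbf f\cap T_i^{-1}U^-$, so that $T_i\mathbf p'_i=\mathbf p_i$. Then
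$$\mathbf f=\bigoplus_{n\ge0}F^{(n)}\mathbf p_i=\bigoplus_{n\ge0}\mathbf p_i'F^{(n)}.\tag{3}$$
Moreover, $\mathbb K\mathbf p_i$ is the kernel of the skew derivation ${}_ir$ of $U^-$. It is defined by ${}_ir(F_j)=\delta_{ij}$ and ${}_ir(xy)={}_ir(x)y+q^\gamma x\,{}_ir(y)$, for $x$ of $i$-weight $\gamma$.

The integral form of (3) follows from the rational form. Indeed, ${}_ir$ preserves $\mathbf f$ and sends $F^{(n)}x$ to $q^{1-n}F^{(n-1)}x$ for $x\in\ker{}_ir$. So the components of an element of $\mathbf f$ are integral, by descending induction on $n$. The second decomposition follows from the first by the anti-involution fixing all $F_j$.

**(F3) PBW subalgebras** [Lu, 40.2.1], [BCP, Prop. 2.3]; see also [Ki, §1]. The subalgebras $U^-(u)=U^-\cap T_uU^{\ge0}$, for $u\in W$, satisfy $U^-(e)=\mathbb K$ and $U^-(s_iu)=\bigoplus_{n\ge0}F^nT_iU^-(u)$ when $s_iu>u$.

Put $\mathbf f(u)=\mathbf f\cap U^-(u)$. If $s_iu>u$, then (F1) and (3) give
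$$\mathbf f(u)\subset\mathbf p_i',\qquad \mathbf f(s_iu)=\bigoplus_{n\ge0}F^{(n)}T_i\mathbf f(u).\tag{4}$$

**(F4) Demazure modules** [Ka, §§3.1–3.3]. The module $V=V(\lambda)$ has an $\mathcal A$-basis $G(b)$ indexed by its crystal $B$. There are finite subsets $B_y\subset B$, for $y\in W$, with the following properties.

- They increase with $y$ and have union $B$. The set $B_e$ consists of the highest element.
- The $\mathcal A$-span $V_y$ of $G(B_y)$ is stable under $U^+_{\mathcal A}$.
- An $i$-string meets $B_y$ in the empty set, in its highest element, or in the whole string.
- If $s_iy>y$, then $B_{s_iy}$ is the union of the $i$-strings that meet $B_y$.

Let $V^{\ge L}$ be the span of the $G(b)$ for $b$ on $i$-strings with at least $L+1$ elements. For a string $b_0,\dots,b_L$, listed from the top,
$$E^{(r)}G(b_k)\equiv{L-k+r\brack r}G(b_{k-r})\pmod{V^{\ge L+1}},\tag{5}$$
where the right side is zero if $r>k$.

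## 3. Twisting functors over $\mathcal A$

Fix $i$. For $x\in\mathbb K\mathbf p_i$ of $i$-weight $\gamma$, put
$$\delta(x)=xF-q^\gamma Fx,\qquad \delta^{(a)}=\delta^a/[a]!.$$
Then ${}_ir(\delta x)=0$, so $\delta$ preserves $\mathbb K\mathbf p_i$. It is locally nilpotent there. Indeed, $T_i^{-1}\delta^a(x)$ lies in $U^-$ and has weight $s_i\operatorname{wt}(x)+a\alpha_i$.

This local nilpotence and the defining relations of $U$ show that the powers of $F$ form an Ore set in $U$. In the localization, define *negative divided powers* by
$$F^{(n)}=(-1)^{n+1}[-n-1]!\,F^n\qquad(n<0).$$
They satisfy $FF^{(n-1)}=[n]F^{(n)}$ for $n\neq0$.

For all $n\in\mathbb Z$,
$$xF^n=\sum_{a\ge0}q^{(n-a)(\gamma-a)}{n\brack a}F^{n-a}\delta^a(x).$$
This is clear for $n=0$. By the $q$-Pascal rule, right multiplication by $F$ takes the right side for $n$ to the right side for $n+1$, which proves it in general. Hence
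$$xF^{(n)}=\sum_a q^{(n-a)(\gamma-a)}F^{(n-a)}\delta^{(a)}(x).\tag{6}$$
Here $0\le a\le n$ if $n\ge0$, and $a$ runs over all nonnegative integers if $n<0$.

Let $\mathbf f_i=\bigoplus_{n\ge0}\mathcal AF^{(n)}$. For an $\mathbf f_i$-module $M$, let $S_iM$ be the $\mathcal A$-span of the elements $F^{(n)}\otimes m$, with $n<0$ and $m\in M$, in
$$(\mathbb K[F^{\pm1}]/\mathbb K[F])\otimes_{\mathbb K[F]}M_{\mathbb K}=\operatorname{coker}\big(M_{\mathbb K}\to M_{\mathbb K}[F^{-1}]\big).$$
This defines an additive functor that commutes with direct sums and preserves surjections. For $n<0\le r$ we have, modulo $\mathbb K[F]$,
$$F^{(r)}F^{(n)}={n+r\brack r}F^{(n+r)},\tag{7}$$
where both sides vanish if $n+r\ge0$.

**Lemma 1.** *Let $D\subset\mathbf p_i$ be a graded $\mathcal A$-subalgebra such that $\hat D=\bigoplus_{n\ge0}F^{(n)}D$ is also a subalgebra. Then $S_i$ takes $\hat D$-modules to $D$-modules. The left $D$-module $S_i\hat D$ is free on the elements $F^{(n)}\otimes1$, $n<0$. In particular, $S_i$ takes projective $\hat D$-modules to projective $D$-modules.*

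*Proof.* Formula (6) for $n\geq0$, together with the directness of (3) over $\mathbb K$, gives $\delta^{(a)}D\subset D$. So the powers of $F$ form an Ore set in $\hat D_{\mathbb K}$. Formula (6) for $n<0$ then shows that $D$ preserves $S_iM$.

By (7), $S_i\hat D=\bigoplus_{n<0}F^{(n)}\otimes D$. By (6), the $\mathcal A$-linear endomorphism
$$F^{(n)}\otimes x\longmapsto x(F^{(n)}\otimes1)$$
of this module is triangular with unit diagonal. Its off-diagonal part is locally nilpotent because $\delta$ is. So it is bijective. ∎

The lemma applies to $(D,\hat D)=(\mathbf p_i,\mathbf f)$. It also applies to $(T_i\mathbf f(u),\mathbf f(s_iu))$ when $s_iu>u$.

**Lemma 2.** *If $M$ is a lattice, so is $S_iM$.*

*Proof.* Stability under $\mathbf f$ follows from Lemma 1, (3) and (7). For $j\ne i$, the elements $E_j^{(r)}$ commute with $F$. Finally, for $m$ of $i$-weight $\mu$ and $n<0$,
$$E^{(r)}(F^{(n)}\otimes m)=\sum_{t=0}^r{\mu+r-n\brack t}F^{(n-t)}\otimes E^{(r-t)}m.\tag{8}$$
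For $r=1$ this is the usual formula for $[E,F^n]$, which holds for all $n\in\mathbb Z$. The general case follows by induction on $r$, using
$${c\brack t}[r+1-t]+{c\brack t-1}[c+r-t+2]=[r+1]{c+1\brack t}$$
with $c=\mu+r-n$. ∎

Let $\mathsf T_iM$ be $S_iM$ with the new action $u*m=T_i(u)m$. For a word $\mathbf i=(i_1,\dots,i_k)$, put $\mathsf T_{\mathbf i}=\mathsf T_{i_1}\cdots\mathsf T_{i_k}$. Call a lattice *$w$-projective* if it is projective as a left $\mathbf f(w^{-1})$-module.

**Lemma 3.** *Let $\mathbf i$ be a reduced word for $w$.*

*(a) For every $u\in W$, the left $\mathbf f(u)$-module $\mathbf f$ is projective. So is $\mathbf p_j'$ if $s_ju>u$.*

*(b) The functor $\mathsf T_{\mathbf i}$ takes $w$-projective lattices to $\mathcal A$-projective lattices. It preserves short exact sequences of $w$-projective lattices.*

*(c) If $M$ is $w$-projective and $\operatorname{ch}M=\sum_\nu c_\nu\operatorname{ch}M(\nu)$ is a finite sum, then $\operatorname{ch}\mathsf T_{\mathbf i}M=\sum_\nu c_\nu\operatorname{ch}M(w\cdot\nu)$.*

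*Proof.* (a) We induct on $\ell(u)$. Suppose $\mathbf f$ is projective over $\mathbf f(u)$, and let $s_ju>u$. By (3) and (4), $\mathbf p'_j$ is a direct summand of this module, so it is projective. Applying $T_j$, we see that $\mathbf p_j$ is projective over $D=T_j\mathbf f(u)$. By (3) and (4) again, $\mathbf f\cong\mathbf f(s_ju)\otimes_D\mathbf p_j$. So $\mathbf f$ is projective over $\mathbf f(s_ju)$.

(b) Write $w=w's_i$, where $i$ is the last letter of $\mathbf i$. By Lemma 1, $\mathsf T_i$ takes $w$-projective lattices to $w'$-projective lattices. A short exact sequence of $w$-projective lattices splits over $\mathbf f(w^{-1})\supset\mathbf f_i$, so $S_i$ preserves it. Now induct on $\ell(w)$.

(c) By the proof of (b), it suffices to treat one functor $\mathsf T_i$. The graded $\mathbb K[F]$-module $M_{\mathbb K}$ is torsion-free, and its $\alpha_i$-strings of weights are bounded above. So it is graded free. By (3), its space of generators has character $\sum c_\nu e^\nu\operatorname{ch}\mathbf p_i$. Therefore
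$$\operatorname{ch}\mathsf T_iM=\sum_\nu c_\nu e^{s_i\nu}\operatorname{ch}\mathbf p_i'\sum_{n\ge1}e^{-n\alpha_i}=\sum_\nu c_\nu\operatorname{ch}M(s_i\cdot\nu).\qquad∎$$

## 4. An integral map from $\mathsf T_i$ to the identity

Let $M$ be a lattice on which $E=E_i$ is locally nilpotent. For $n\in\mathbb Z$ and $m\in M$ of $i$-weight $\mu$, put $d=\mu-n$ and define
$$\Theta_n(m)=(-1)^nq^{-n(d+1)}\sum_{b\ge\max(0,-d)}(-1)^bq^{-b(n+1)}F^{(d+b)}E^{(b)}m.\tag{9}$$
Only ordinary divided powers occur here. So $\Theta_n$ preserves $M$ and commutes with homomorphisms of lattices.

**Lemma 4.** *If $F$ is also locally nilpotent on $M$, then $\Theta_n=0$ for $n<0$. If $M_{\mathbb K}$ is integrable, then $\Theta_n(m)=\sigma(F^{(n)}m)$ for $n\ge0$.*

*Proof.* By complete reducibility in rank one over $\mathbb K$, we may take $m=\eta_k$ as in (F1). Then $\mu=L-2k$ and $d+k=L-n-k$. If $d+k\notin[0,L]$, all the vectors in question vanish. Otherwise $0\le n+k\le L$, and
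$$F^{(d+b)}E^{(b)}\eta_k=(-1)^b{k-L-1\brack b}{d+k\brack k-b}\eta_{d+k}.$$
Apply the $q$-Vandermonde identity
$$\sum_{b=0}^kq^{b(x+y)}{x\brack b}{y\brack k-b}=q^{kx}{x+y\brack k}$$
with $x=k-L-1$ and $y=d+k$, so that $x+y=-n-1$. It gives
$$\Theta_n(\eta_k)=(-1)^{n+k}q^{-(n+k)(L-n-k+1)}{n+k\brack k}\eta_{L-n-k}.$$
For $n\ge0$ this equals $\sigma(F^{(n)}\eta_k)$, by (F1). For $n<0$ the binomial vanishes, since $0\le n+k<k$. ∎

From now on, fix a dominant weight $\lambda$ and put $V=V(\lambda)$.

**Proposition 5.** *Let $M$ be a lattice such that $M_{\mathbb K}$ is a subquotient of $(M(0)\otimes V)_{\mathbb K}$. Then*
$$\phi_i:\mathsf T_iM\to M,\qquad F^{(n)}\otimes m\mapsto\Theta_n(m),$$
*is a well-defined $U_{\mathcal A}$-homomorphism, natural in $M$.*

*Proof.* We claim the following identities for all $n\in\mathbb Z$, all $j\neq i$, and all weight vectors $m\in M_{\mathbb K}$ of $i$-weight $\mu$:
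$$\begin{aligned}
\Theta_n(Fm)&=[n+1]\Theta_{n+1}(m),\\
T_i^{-1}(F)\,\Theta_n(m)&=[n+1]\Theta_{n+1}(m),\\
T_i^{-1}(E)\,\Theta_n(m)&=\Theta_n(Em)+[\mu-n+1]\Theta_{n-1}(m),\\
T_i^{-1}(E_j)\,\Theta_n(m)&=\Theta_n(E_jm),\\
T_i^{-1}(F_j)\,\Theta_n(m)&=\sum_{a\ge0}q^{(n-a)(-a_{ij}-a)}\Theta_{n-a}\big(\delta^{(a)}(F_j)m\big).
\end{aligned}\tag{10}$$
For $n<0$, the first identity says that $\phi_i$ is balanced over $\mathbb K[F]$, hence well defined. By (6), (7) and (8), the others say that $\phi_i(um')=T_i^{-1}(u)\phi_i(m')$ for the Chevalley generators $u$, with the untwisted action on the source. The same holds for the Cartan generators, by comparing weights. So (10) implies the proposition.

The identities pass to subquotients, so we may take $M=M(0)\otimes V$. On an integrable module, they hold for $n\ge\max(1,-a_{ij})$. To see this, apply $\sigma$ to the formulas that commute a generator past $F^{(n)}$, and use Lemma 4.

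We deduce the general case by interpolation. For each integer $z\geq0$, identify $(M(z\rho)\otimes V)_{\mathbb K}$ with $U^-\otimes_{\mathbb K}V_{\mathbb K}$. Grade this space by the weights at $z=0$. The graded pieces are finite-dimensional. The generators of $U$ act by matrices whose entries are Laurent polynomials in $v^z$ over $\mathbb K$.

Fix $m$, $n$ and one identity in (10). Consider that identity in $M(z\rho)\otimes V$, with $n$ replaced by $n+z$. All $i$-weights also increase by $z$. So the integer $d$ in each occurrence of (9) is independent of $z$. The difference of the two sides is therefore $(-1)^z$ times a Laurent polynomial in $v^z$, with coefficients in one fixed graded piece.

For $z\gg0$, this piece maps injectively to the integrable module $(V(z\rho)\otimes V)_{\mathbb K}$. So the Laurent polynomial vanishes for all large $z$, and hence identically. Taking $z=0$ proves (10). ∎

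For a submodule $M'\subset M$, put
$$\tau_iM'=\sum_{n<0}\Theta_n(M')\subset M'.$$
If $g:M''\to M$ is a homomorphism of lattices, then $\phi_i\circ\mathsf T_i(g)$ has image $\tau_i(gM'')$. In particular, $\tau_iM'$ is a submodule.

## 5. Modules induced from Demazure modules

Call $N$ a *layer* if $N=V_y$, or if $N=V_{y'}/V_y$ with $y\le y'$. For $N$ a layer or $N=V$, define the lattice
$$\operatorname{Ind}N=\mathbf f\otimes N\subset U\otimes_{U^{\ge0}}N_{\mathbb K}.$$
Then $\operatorname{Ind}V_e=M(\lambda)$.

The homomorphism $\operatorname{Ind}V\to M(0)\otimes V$ given by $x\otimes m\mapsto x(m_0\otimes m)$ is an isomorphism. Indeed, it is triangular with unit diagonal with respect to the degree of the first factor. We identify these two modules. Proposition 5 then applies to every $\operatorname{Ind}N$.

The map $\phi_i$ for $\operatorname{Ind}N$ restricts to an $\mathcal A$-linear map
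$$\phi_i^N:\bigoplus_{n<0}F^{(n)}\otimes N\longrightarrow\bigoplus_{n\ge0}F^{(n)}\otimes N.$$

**Lemma 6.** *For every layer $N$ and every $i$, the map $\phi_i^N$ is injective with $\mathcal A$-projective cokernel. It is bijective if $N=V_{s_iy}/V_y$ with $s_iy>y$.*

*Proof.* By (9), $\phi_i^N$ depends only on the grading of $N$ and the operators $E^{(b)}$. It is compatible with filtrations of $N$ that are stable under these operators.

Let $N_L=\bigoplus_{k=0}^L\mathcal A\eta_k$ be the rank one Weyl module. By (F4) and (5), $N$ has a finite filtration whose quotients are of two kinds: $\mathcal A\eta_0\subset N_L$ and $N_L/\mathcal A\eta_0$, with $L\ge0$. If $N=V_{s_iy}/V_y$, only the second kind occurs. By the snake lemma, it suffices to prove split injectivity for the first kind and bijectivity for the second.

For $\mathcal A\eta_0$, the map sends $F^{(n)}\otimes\eta_0$ to a unit multiple of $F^{(L-n)}\otimes\eta_0$. So it is split injective.

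For $N_L/\mathcal A\eta_0$, the map is a direct sum of blocks indexed by $g\ge1$. The block $g$ has source basis
$$F^{(L-k-g)}\otimes\eta_k,\qquad\max(1,L-g+1)\le k\le L,$$
and target basis
$$F^{(g-k')}\otimes\eta_{k'},\qquad1\le k'\le\min(g,L).$$
If $g\ge L$, its matrix is triangular with unit diagonal.

If $g<L$, put $c=L-k\in[0,g-1]$ and $x=L-k'\in[L-g,L-1]$. In (9) we then have $n=c-g$ and $b=x-c$. Up to a unit depending only on the column, the matrix entry is
$$(-1)^{x-c}q^{-(x-c)(c-g+1)}{x\brack c}.$$
After rescaling rows and columns by units, the entry becomes $\Lambda(x,c)=q^{-c(x-c)}{x\brack c}$. These polynomials satisfy
$$\Lambda(x,0)=1,\qquad \Lambda(x+1,c)-\Lambda(x,c)=q^{-2(x+1-c)}\Lambda(x,c-1).$$
Subtract consecutive rows and expand along the column $c=0$. Up to units, this leaves a matrix of the same form and of size $g-1$, again with consecutive values of $x$. By induction the determinant is a unit. ∎

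For a word $\mathbf i=(i_1,\dots,i_k)$, put
$$\Gamma_{\mathbf i}(N)=\tau_{i_1}\cdots\tau_{i_k}\operatorname{Ind}N.$$
By the remark at the end of §4, this is the image of the homomorphism
$$\Phi_{\mathbf i}=\phi_{i_1}\circ\mathsf T_{i_1}(\phi_{i_2})\circ\cdots\circ\mathsf T_{i_1}\cdots\mathsf T_{i_{k-1}}(\phi_{i_k}):\ \mathsf T_{\mathbf i}\operatorname{Ind}N\to\operatorname{Ind}N.$$
Every $\phi_{i_r}$ here is the map for $\operatorname{Ind}N$ itself. The map $\Phi_{\mathbf i}$ is natural in $N$.

**Proposition 7.** *Let $N$ be a layer and $\mathbf i$ a reduced word for $w$. Then $\Phi_{\mathbf i}$ is injective with $\mathcal A$-projective cokernel, and*
$$\operatorname{ch}\Gamma_{\mathbf i}(N)=w(\operatorname{ch}N)\operatorname{ch}M(w\cdot0).\tag{11}$$
*For $y\le y'$, the following sequence is exact:*
$$0\to\Gamma_{\mathbf i}(V_y)\to\Gamma_{\mathbf i}(V_{y'})\to\Gamma_{\mathbf i}(V_{y'}/V_y)\to0.\tag{12}$$

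*Proof.* Put $M=\operatorname{Ind}N$. For any $j$, Lemma 1 and (3) give isomorphisms of left $\mathbf p'_j$-modules
$$\mathsf T_jM\cong\mathbf p_j'\otimes\bigoplus_{n<0}F_j^{(n)}\otimes N,\qquad M\cong\mathbf p_j'\otimes\bigoplus_{n\ge0}F_j^{(n)}\otimes N.$$
Since $\phi_j$ is $\mathbf p'_j$-linear, it becomes $1\otimes\phi_j^N$. By Lemma 6 we obtain an exact sequence of lattices
$$0\to\mathsf T_jM\xrightarrow{\phi_j}M\to Z\to0,$$
in which all three terms are projective over $\mathbf p_j'$.

Suppose $ws_j>w$. By Lemma 3(a), all three terms are $w$-projective. By Lemma 3(b), $\mathsf T_{\mathbf i}(\phi_j)$ is injective with $\mathcal A$-projective cokernel. Since $\Phi_{(\mathbf i,j)}=\Phi_{\mathbf i}\circ\mathsf T_{\mathbf i}(\phi_j)$, the first assertion follows by induction on length.

Thus $\Gamma_{\mathbf i}(N)\cong\mathsf T_{\mathbf i}\operatorname{Ind}N$, naturally in $N$. Each $\operatorname{Ind}N$ is free over $\mathbf f$, hence $w$-projective. So (11) follows from Lemma 3(c), and (12) follows from Lemma 3(b). ∎

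**Proposition 8.** *Let $\mathbf i$ be a reduced word for $w$. Then:*

*(a) $\Gamma_{\mathbf i}(V_e)=M_w(\lambda)$;*

*(b) $\Gamma_{\mathbf i}(V)=M_w(0)\otimes V$;*

*(c) $\Gamma_{\mathbf i}(V_y)=\operatorname{Ind}V_y\cap(M_w(0)\otimes V)$.*

*Proof.* (a) On a singular vector of $i$-weight $\mu\ge0$, the operator $\Theta_{-1}$ acts as a unit multiple of $F^{(\mu+1)}$. Hence $m_w\in\Gamma_{\mathbf i}(V_e)$. Since $U^-$ is a domain, $Um_w$ has character $\operatorname{ch}M(w\cdot\lambda)$. By (11), $\Gamma_{\mathbf i}(V_e)_{\mathbb K}=Um_w$. By Proposition 7, $\Gamma_{\mathbf i}(V_e)$ is saturated in $M(\lambda)$. This proves (a).

(b) Let $s_iu>u$. The $U$-module $(M_u(0)/M_{s_iu}(0))_{\mathbb K}$ is generated by a vector killed by a power of $F_i$. So $F_i$ is locally nilpotent on it, and also on its tensor product with $V_{\mathbb K}$. Since $M_{s_iu}(0)\otimes V$ is saturated, Lemma 4 gives
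$$\tau_i(M_u(0)\otimes V)\subset M_{s_iu}(0)\otimes V.$$
By induction, $\Gamma_{\mathbf i}(V)\subset M_w(0)\otimes V$.

The Bruhat order is directed, so $\Gamma_{\mathbf i}(V)$ is the directed union of the modules $\Gamma_{\mathbf i}(V_y)$. Each of them is saturated in $\operatorname{Ind}V$, and hence so is the union. By (11) and the $W$-invariance of $\operatorname{ch}V$, the union has character $\operatorname{ch}V\cdot\operatorname{ch}M(w\cdot0)$. This is the character of $M_w(0)\otimes V$, whose weight spaces have finite rank. So the inclusion is an equality.

(c) By (12), $\Gamma_{\mathbf i}(V_y)=\operatorname{Ind}V_y\cap\Gamma_{\mathbf i}(V_{y'})$ for all $y'\ge y$. Take the union over $y'$ and apply (b). ∎

By Proposition 8 and (12), $\Gamma_{\mathbf i}(N)$ depends only on $w$. We denote it by $\Gamma_w(N)$.

If $w\le w'$, then some reduced word for $w$ is a subword of a reduced word for $w'$. Each $\tau_i$ preserves inclusions and satisfies $\tau_iM'\subset M'$. Hence $\Gamma_{w'}(N)\subset\Gamma_w(N)$. For $N=V_e$, this is the inclusion used in §1.1.

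## 6. Proof of Theorem A

For $N$ a layer or $N=V$, let $\mathcal C(N)$ be the complex with terms $\bigoplus_{\ell(w)=n}\Gamma_w(N)$ and differential given by the signed inclusions. By Proposition 8,
$$\mathcal C(V_e)=C(\lambda),\qquad \mathcal C(V)=\bigcup_y\mathcal C(V_y)=C(0)\otimes V.$$

**Step 1. If $s_jy>y$ and $N=V_{s_jy}/V_y$, then $\mathcal C(N)$ is acyclic.**

By Lemma 6, $\phi_j=1\otimes\phi^N_j$ is surjective, so $\tau_j\operatorname{Ind}N=\operatorname{Ind}N$. Hence $\Gamma_{ws_j}(N)=\Gamma_w(N)$ whenever $ws_j>w$.

Let $\bar w$ be the shorter of $w$ and $ws_j$. The map $w\mapsto\bar w$ preserves the Bruhat order. So, for each $p\geq0$, the summands with $\ell(\bar w)\le p$ form a subcomplex, and these subcomplexes exhaust $\mathcal C(N)$. The successive quotients are direct sums of two-term complexes
$$\Gamma_{\bar ws_j}(N)\xrightarrow{\ \pm1\ }\Gamma_{\bar w}(N).$$
These are acyclic, and therefore so is $\mathcal C(N)$.

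**Step 2. Comparison of $C(\lambda)$ with $C(0)$.**

By (12) and Step 1, the inclusion $\mathcal C(V_y)\subset\mathcal C(V_{s_jy})$ is a quasi-isomorphism when $s_jy>y$. By induction on $\ell(y)$, so is every inclusion $\mathcal C(V_e)\subset\mathcal C(V_y)$. Passing to the directed union, and using that $V$ is $\mathcal A$-free, we obtain graded isomorphisms
$$H_n(C(\lambda))\cong H_n(C(0))\otimes V(\lambda)\tag{13}$$
for all $n$ and all dominant $\lambda$.

**Step 3. Vanishing.**

Let $n>0$, and let $\beta$ be a nonnegative integral combination of simple roots. Choose $\lambda'=z\rho$ with $z\ge\operatorname{ht}\beta$. For $w\ne e$, the height of $\lambda'-w\cdot\lambda'$ is at least $z+1$. So $C_n(\lambda')$ vanishes in weight $\lambda'-\beta$.

By (13), $H_n(C(0))_{-\beta}\otimes V(\lambda')_{\lambda'}$ is a direct summand of $H_n(C(\lambda'))_{\lambda'-\beta}=0$. As $\beta$ was arbitrary, $H_n(C(0))=0$. Applying (13) again gives $H_n(C(\lambda))=0$ for every dominant $\lambda$.

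In degree zero, $F_i^{(a)}m_0\in M_{s_i}(0)$ for all $a\ge1$, so $H_0(C(0))=\mathcal A$. Then (13) identifies $H_0(C(\lambda))$ with $V(\lambda)$, sending $m_\lambda$ to the highest weight vector.

Finally, by Propositions 7 and 8(a), each weight space of $M_w(\lambda)$ is a direct summand of a weight space of $M(\lambda)$. So it is finitely generated and projective. Only finitely many $w$ contribute to a given weight. A bounded exact complex of projective modules is contractible, so exactness survives every base change. ∎

## 7. Proof of Theorem B

Let $\mathcal B=G/B^-$ be the flag scheme over $\mathbb Z$. Let $Y_w=B^+wB^-/B^-$ be the Schubert cell of codimension $\ell(w)$. Write $\mathbb D$ for the graded contragredient dual.

We use the following facts from [Ke]; see also [A2, §§3–4]. The terms of $\mathcal K^\bullet_{\mathbb Z}(\lambda)$ are direct sums of the modules
$$H_w=H^{\ell(w)}_{Y_w}(\mathcal B,\mathcal L(\lambda))$$
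over the Kostant form. The module $H_w$ is $\mathbb Z$-free with character $\operatorname{ch}M(w\cdot\lambda)$. The dual $\mathbb DH_e$ is the Verma module $M_{\mathbb Z}(\lambda)$. The differential has components $H_w\to H_{w'}$ only for $w\lessdot w'$, and these are the connecting maps in local cohomology.

**The terms.** Suppose $ws_j>w$, and put $\ell=\ell(w)$. Let $\pi:\mathcal B\to\mathcal B_j$ be the $\mathbb P^1$-fibration attached to $j$, and put $Y=\pi(Y_w)$. Then $\pi^{-1}Y=Y_w\cup Y_{ws_j}$. Since $\lambda$ is dominant, $R^1\pi_*\mathcal L(\lambda)=0$. So the cokernel of $H_w\to H_{ws_j}$ embeds in
$$H^{\ell+1}_{\pi^{-1}Y}(\mathcal B,\mathcal L(\lambda))=H^{\ell+1}_Y(\mathcal B_j,\pi_*\mathcal L(\lambda)).$$
This group vanishes, because $Y$ is cut out by $\ell$ equations in an affine open chart. Thus $\mathbb DH_{ws_j}\to\mathbb DH_w$ is injective with saturated image.

Composing along a reduced word embeds $\mathbb DH_w$ as a saturated submodule of $M_{\mathbb Z}(\lambda)$ with character $\operatorname{ch}M(w\cdot\lambda)$. There is only one such submodule. Indeed, its rational span contains a singular vector of weight $w\cdot\lambda$, so by characters it is the unique Verma submodule of that highest weight. By Propositions 7 and 8(a), $M_w(\lambda)\otimes_{\mathcal A}\mathbb Z$ is also such a submodule. So the two coincide.

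**The differentials.** Over $\mathbb Q$, homomorphism spaces between Verma modules have dimension at most one. So each component $\mathbb DH_{w'}\to\mathbb DH_w$ is $c(w',w)$ times the inclusion, with $c(w',w)\in\mathbb Q$. When $w'=ws_j$, saturation gives $c(w',w)=\pm1$.

We arrange $c=\epsilon$ by induction on $\ell(w')$. Choose a simple reflection $s$ with $w's<w'$. Change the identification of the $w'$-summand by a sign, if needed, so that $c(w',w's)=\epsilon(w',w's)$.

Let $w\lessdot w'$ be any other cover. By the lifting property of the Bruhat order, $ws<w$, and the interval $[ws,w']$ has middle elements $w$ and $w's$. The functions $c$ and $\epsilon$ already agree on three of its four edges. Since both differentials square to zero, they agree on the fourth. ∎

## 8. Proofs of Theorem C and Corollary D

### Proof of Theorem C

Identify $M(0)$ with $\mathbf f$, and normalize the signs so that $\epsilon(s_i,e)=1$ for all $i$. Let $\mathbf f_j^+$ be the augmentation ideal of $\mathbf f_j$. By (3),
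$$M_{s_j}(0)=\bigoplus_{n\ge1}\mathbf p_j'F_j^{(n)}\cong\mathbf f\otimes_{\mathbf f_j}\mathbf f_j^+.\tag{14}$$

Let $i\ne j$. By (14) and Lemma 1, $S_iM_{s_j}(0)$ is generated over $\mathbf p_i$ by the elements $F_i^{(k)}\otimes F_j^{(n)}$ with $k<0$ and $n\ge1$. The vector $F_j^{(n)}\in M(0)$ is killed by $E_i$ and has $i$-weight $-a_{ij}n$. So $\phi_i$ sends this generator to a unit multiple of $F_i^{(-a_{ij}n-k)}F_j^{(n)}$. By Proposition 8(a),
$$M_{s_is_j}(0)=\tau_iM_{s_j}(0)=\sum_{n\ge1,\ m>-a_{ij}n}\mathbf f\,F_i^{(m)}F_j^{(n)}.\tag{15}$$

Let $\tilde{\mathbf f}$ be the algebra with generators $\theta_i^{(n)}$ and relations (1) and (2). Let $\pi:\tilde{\mathbf f}\to\mathbf f$ be the natural graded surjection. We prove that $\pi$ is bijective in weight $-\beta$, by induction on $\operatorname{ht}\beta$. The case $\beta=0$ is clear.

By induction, each homogeneous $x\in\mathbf f$ of smaller height has a unique homogeneous lift $\tilde x$. Using (14), define
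$$\psi:C_1(0)_{-\beta}\to\tilde{\mathbf f}_{-\beta},\qquad x\otimes F_j^{(n)}\mapsto\tilde x\,\theta_j^{(n)}.$$
This is well defined by (1) and the uniqueness of lifts. It is surjective, and $\pi\psi=\partial_1$.

We claim that $\psi\partial_2=0$. Let $c_r$ be the coefficient of the $r$-th term in (2); each $c_r$ is a unit. By (15), $C_2(0)_{-\beta}$ is spanned by elements $xF_i^{(m)}F_j^{(n)}\in M_{s_is_j}(0)$ with $m>-a_{ij}n$. Up to sign, $\partial_2$ sends such an element to
$$xF_i^{(m)}\otimes F_j^{(n)}+c_m^{-1}\sum_{r<m}c_r\,xF_i^{(r)}F_j^{(n)}\otimes F_i^{(m-r)}\ \in\ M_{s_j}(0)\oplus M_{s_i}(0).$$
The image of this under $\psi$ is $c_m^{-1}\tilde x$ times the relation (2), which is zero in $\tilde{\mathbf f}$. This proves the claim.

By Theorem A, in weight $-\beta$ we have $\ker\partial_1=\operatorname{im}\partial_2\subset\ker\psi$. Since $\psi$ is surjective and $\pi\psi=\partial_1$, the map $\pi$ is injective in this weight. ∎

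### Proof of Corollary D

Presentations commute with base change. So by Theorem C it suffices to check that the assignment respects (1) and (2). Put $\zeta_i^*=\zeta_i^{l_i^2}$.

For (1), both sides map to zero if $l_i\nmid a+b$. Suppose $l_i\mid a+b$. By [Lu, 34.1.2], ${a+b\brack a}_{\zeta_i}$ vanishes if $l_i\nmid a$, and otherwise equals ${(a+b)/l_i\brack a/l_i}_{\zeta_i^*}$. So (1) is respected.

For (2), the $r$-th term maps to zero unless $m=l_im'$, $n=l_jn'$ and $r=l_ir'$ for integers $m',n',r'$. In that case
$$-a_{ij}n-m=l_i(-a^*_{ij}n'-m'),$$
so $m'>-a^*_{ij}n'$.

We also have $(-\zeta_i)^{l_i}=-\zeta_i^*$. For odd $l_i$, this holds because $\zeta_i^{l_i}=\pm1$ equals $\zeta_i^*$. For even $l_i$, it holds because $\zeta_i^{l_i}=-1$ and $\zeta_i^*=1$. Therefore
$$(-1)^r\zeta_i^{\,r(1-a_{ij}n-m)}=(-1)^{r'}(\zeta_i^*)^{r'(1-a^*_{ij}n'-m')}.$$
So the image of (2) either vanishes term by term or is the relation (2) of $\mathbf f^*$ for $(m',n')$. ∎
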